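# The Galois groupoid of isomonodromy equations and the irreducibility of Garnier systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Malgrange–Galois groupoid of the isomonodromy equations for logarithmic $\mathrm{SL}_r$-connections in every rank and every genus, assuming regular local monodromy in genus at most one. It is the full symplectic groupoid, with the single exception of Picard's case of Painlevé VI. We deduce that generic solutions are irreducible in the sense of Painlevé, Nishioka and Umemura. For Garnier systems, we prove this for every non-algebraic solution whose monodromy group is Zariski dense and whose local monodromies are non-central.

## 1. Introduction

Fassarella and Loray [FL] describe the moduli space of rank 2 logarithmic connections on an elliptic curve with two poles, with its symplectic form and its Lagrangian fibrations. When the pointed curve moves, spaces of this kind become the phase spaces of the isomonodromy equations: Painlevé VI, the Garnier and Schlesinger systems, and their analogues in higher genus.

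Two questions about such equations go back to Painlevé and Drach. Is the symplectic form the only algebraic structure they preserve? Are their solutions new functions? We answer both.

### Setting

Let $G=\mathrm{SL}_r(\mathbb C)$ with $r\ge2$. Let $\Sigma$ be an oriented surface of genus $g$ with $n$ punctures, and $\Gamma$ its pure mapping class group. A *standard system* is a system of geometric generators of $\pi_1(\Sigma)$, with the punctures in any order, satisfying
$$[a_1,b_1]\cdots[a_g,b_g]\,c_1\cdots c_n=1,\qquad [a,b]=aba^{-1}b^{-1}.$$

Fix a conjugacy class $C_i\subset G$ at each puncture. Let $X$ be the variety of conjugacy classes of irreducible representations $\rho$ with $\rho(c_i)\in C_i$. It is smooth and symplectic, of dimension
$$2N=(2g-2)(r^2-1)+\sum_i\dim C_i.$$

A class is *regular* if its minimal polynomial has degree $r$, for example if its eigenvalues are distinct. We assume throughout that $X\neq\emptyset$ and that one of the following holds:

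- $g\ge2$, with arbitrary $n\ge 0$ and arbitrary classes;
- $g=1$ and at least one class is regular;
- $g=0$, $n\ge4$ and all classes are regular.

No genericity is imposed on the eigenvalues. In rank 2 every non-central class is regular, so after deleting central punctures all cases with $N>0$ are covered.

The *Picard case* is $r=2$, $(g,n)=(0,4)$, with the four traces either all $0$, or all $\pm2$ with product $-16$.

Let $B$ be an irreducible variety étale over $\mathcal M_{g,n}$. Choose residue classes giving the local monodromies $C_i$, with no two eigenvalues at a point differing by a nonzero integer. Let $M\to B$ be the moduli space of irreducible logarithmic connections with these residues and fixed determinant. It carries the isomonodromy foliation $\mathcal F$. For $g=0$ this is the Schlesinger system, and for $g=0$, $r=2$ it is the Garnier system. The case $(g,n,r)=(1,2,2)$ is that of [FL], up to a rank one twist.

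Let $P_k$ be the variety of $k$-jets at $0$ of Darboux charts $(\mathbb C^{2N},0)\to M_t$, for $t\in B$. It is a principal bundle over $M$ under the connected group $G_k$ of $k$-jets of symplectomorphisms of $(\mathbb C^{2N},0)$. The holonomy of $\mathcal F$ is symplectic, so $\mathcal F$ lifts to a foliation $\mathcal F_k$ of $P_k$.

### Results

In the following four statements we exclude the Picard case.

**Theorem A.** *For every $k\geq 0$, every rational first integral of $\mathcal F_k$ is constant. The $k$-jets of the holonomy maps $M_t\to M_{t'}$ are Zariski dense among all symplectic $k$-jets between fibres. That is, the Galois groupoid of $\mathcal F$ in the sense of Malgrange [Mal] is the full transversely symplectic groupoid.*

The conclusion is false in the Picard case [CL], so the exception is necessary.

The foliation $\mathcal F$ is a system of algebraic differential equations over the partial differential field $K_0=\mathbb C(B)$. Call a solution $y$ *generic* if $\operatorname{trdeg}_{K_0}K_0(y)=2N$. An analytic solution is generic exactly when its leaf is Zariski dense. We will see that this holds for almost every $\rho\in X$.

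**Theorem B (irreducibility).** *Let $y$ be a generic solution. For every differential field $K\supset K_0$,*
$$\operatorname{trdeg}_K K(y)\in\{0,2N\}.$$
*The value is $2N$ if $K$ is obtained from $K_0$ by finitely many extensions, each strongly normal or of transcendence degree less than $2N$.*

Thus $y$ cannot be obtained from linear equations, abelian functions and nonlinear systems of lower order. In rank 2 we can decide genericity for individual solutions.

**Theorem C.** *Let $r=2$.*

1. *If the orbit $\Gamma\rho$ is Zariski dense in $X$, the solution with monodromy $\rho$ is generic.*
2. *If $g=0$ and $\rho$ has Zariski dense image in $\mathrm{SL}_2$, the solution with monodromy $\rho$ is algebraic or generic.*
3. *If $g=0$ and at most three of the classes have trace zero, the system is strongly minimal: every solution in $M$ has transcendence degree $0$ or $2N$ over every differential field $K\supset K_0$.*

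The finite orbits behind the algebraic solutions in (2) are classified in [LLL, BM].

**Corollary D.** *Let $f$ be a nonconstant holomorphic function on $X$, such as a nonconstant trace of monodromy. Regard $f$ as a multivalued function on $M$. Then $f$ and all its partial derivatives with respect to rational coordinates along the fibres of $M\to B$ are algebraically independent over $\mathbb C(M)$.*

We do not treat irregular singularities, or the non-regular classes in genus $0$ and $1$ excluded above. For $r\ge3$ we do not classify the non-generic solutions.

### Previous results

Irreducibility was proved for Painlevé I by Nishioka and Umemura [Ni, Um], and for Painlevé VI by Watanabe [Wa]. Casale computed the Galois groupoid of Painlevé I and related it to irreducibility [Ca1, Ca2]. Other Painlevé equations are treated in [CW, CD].

Cantat and Loray [CL] proved Theorem A for Painlevé VI. A version with parameters is in [BCD]. A simplified proof is given in [DDLT], where higher-dimensional character varieties are proposed for further study. Classical solutions and reductions of Garnier systems are studied in [Maz]. To my knowledge, Theorems A and B were not known in any case with $2N>2$.

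Mapping class group orbits of points have been studied extensively, for instance in [GX, PX, Ba]. Here we need orbits of jets of all orders.

### Method

A differential invariant of a Dehn twist is also invariant under two kinds of Hamiltonian flows: those of the logarithms of the eigenvalues along the curve, and that of the sum of their squares (§6). We show that these Hamiltonians generate all jets of functions at a very general point (§§3–5). No classification of Lie pseudogroups is needed.

The passage from twists to flows follows Goldman and Xia [GX]. The use of periodic fibres of a twist comes from [CL, DDLT]. The idea of deducing irreducibility from the growth of jet spaces is Casale's [Ca2].

## 2. Notation and quoted facts

Let $T\subset G$ be the diagonal torus and $\mathfrak t$ its Lie algebra. We often write $\gamma$ for $\rho(\gamma)$. Let $\chi_\gamma:X\to\mathbb C^{r-1}$ be the characteristic polynomial of $\gamma$. Let $W_\gamma\subset T_x^*X$ be the span of the differentials of its coefficients.

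"General" means outside a proper Zariski closed subset, and "very general" means outside a countable union of these. We write $\xi_h$ for the Hamiltonian vector field of $h$.

**(F1) Riemann–Hilbert correspondence** [De, Si, Iw, In, IS]. The map $M\to B$ is smooth, and $\mathcal F$ and the fibrewise symplectic form are algebraic. Over the universal cover $\tilde B$, monodromy identifies $M$ biholomorphically and symplectically with $\tilde B\times X$, and $\mathcal F$ with the horizontal foliation. The group $\pi_1(B)$ acts on $X$ through a finite index subgroup of $\Gamma$.

**(F2) Twist flows** [Go]; see [GHJW, GX] for punctured surfaces. Let $\delta$ be a simple closed curve with $\rho(\delta)\in T$. The *twist* by $s\in T$ reglues the local system along $\delta$ by $s$. We use two cases.

- If $\delta=a_1$, a loop $e$ crossing $\delta$ once, at the base point and in the direction of $b_1$, becomes $es$.
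- If $g=0$ and $\delta=c_1c_2$, then $c_1,c_2$ are unchanged and $c_j$ becomes $sc_js^{-1}$ for $j\ge3$.

The Dehn twist acts as the twist by $\rho(\delta)^{\pm1}$. Where $\rho(\delta)$ has distinct eigenvalues, write locally $\rho(\delta)=\exp I_\delta$ in an eigenbasis, with $I_\delta\in\mathfrak t$. For $\ell\in\mathfrak t$, the Hamiltonian flow of $\operatorname{tr}(\ell I_\delta)$ at time $z$ is the twist by $\exp(z\ell)$. This holds up to a constant rescaling of time, which plays no role.

**(F3) Connectedness.** The variety $X_{\mathrm{GL}}$ of irreducible $\mathrm{GL}_r$-representations with local monodromies in the $C_i$ is irreducible. This is due to Simpson [Si] for $n=0$, to Inaba [In, §5] for regular classes with $(g,n)\ne(1,1)$, and to Shu [Sh, main theorem] in general.

**(F4) Dense leaves** [Bo]. If an algebraic foliation on an irreducible variety has no nonconstant rational first integral, then the leaf through a very general point is Zariski dense.

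## 3. Three lemmas on matrices

**Lemma 3.1.** *Let $c\in G$ be regular, with $\operatorname{tr}c\ne2$ if $r=2$. For general $a\in T$ there is $b\in G$ with no zero entry such that $[a,b]$ is conjugate to $c$.*

*Proof.* Let $\chi$ be the characteristic polynomial of $c$. Expanding along the last column gives
$$\det(zb-aba^{-1})=\det\big((z-a_i/a_j)b_{ij}\big)=\sum_{m=1}^r b_{mr}\,p_m(z).$$
The $p_m$ depend only on $a$ and on the matrix $b'$ formed by the first $r-1$ columns of $b$. Like $\chi$, they lie in the $r$-dimensional space of polynomials of degree at most $r$ whose constant term is $(-1)^r$ times the coefficient of $z^r$.

Take distinct $a_i$ and a bidiagonal $b'$ with $b_{jj}=b_{j+1,j}=1$. Then
$$p_m=\pm(z-a_m/a_r)(z-1)^{m-1}\prod_{j=m}^{r-1}(z-a_{j+1}/a_j).$$
These polynomials have distinct orders of vanishing at $1$, so they form a basis. Hence, for general $(a,b')$, the equation $\sum b_{mr}p_m=\chi$ determines the last column as a rational function of $(a,b')$. The resulting $b$ has determinant $1$, and $[a,b]$ has characteristic polynomial $\chi$.

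In the bidiagonal case, the first $r-1$ columns of $zb-aba^{-1}$ have the coprime maximal minors $(z-1)^{r-1}$ and $\prod_j(z-a_{j+1}/a_j)$. So for general $(a,b')$, the matrix $z-[a,b]$ has rank at least $r-1$ for every $z$. Thus $[a,b]$ is regular and conjugate to $c$.

It remains to show that no $b_{mr}$ vanishes identically. In the bidiagonal case, $p_1,\dots,p_{r-1}$ vanish at $a_r/a_{r-1}$, whereas $\chi$ does not for general $a$. So $b_{rr}\not\equiv0$.

By symmetry in the first $r-1$ indices, if one $b_{mr}$ with $m<r$ vanishes identically, then all do. In that case $\chi/(z-1)$ is the characteristic polynomial of the commutator of the leading $(r-1)\times(r-1)$ blocks of $a$ and $b$. For $r\ge3$ that polynomial varies with $(a,b')$, a contradiction. For $r=2$ we get $\chi=(z-1)^2$, which was excluded. ∎

**Lemma 3.2.** *Let $C,C'$ be regular classes.*

(a) *A general pair in $C\times C'$ is irreducible, and multiplication $C\times C'\to G$ is dominant.*

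(b) *Let $r\ge3$, and let $T^{\rm reg}\subset T$ be the set of matrices with distinct eigenvalues. Every component of*
$$Y=\{(\delta,u)\in T^{\rm reg}\times C':\ \delta u^{-1}\in C\}$$
*dominates $C'$.*

*Proof.* A regular matrix has finitely many invariant subspaces. So a general $u\in C'$ shares no proper nonzero invariant subspace with a given nonscalar matrix. The multiplication map of any two conjugacy classes is a submersion at an irreducible pair, because the annihilator of the image of its differential is the common centralizer. This proves (a).

For (b), we first note that a general $u\in C'$ has three properties.

(i) *The pair $(\delta,u)$ is irreducible for every nonscalar $\delta\in T$.* Apply the first observation to the finitely many nontrivial coordinate projectors.

(ii) *All principal minors of $u^{-1}$ are nonzero.* Indeed, a subspace $V$ and its image $u^{-1}V$ have a common complement, so no principal minor vanishes on the whole class.

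(iii) *The trace pairing between diagonal matrices and $\mathbb C[u]$ is nondegenerate.* Take $u$ in companion form, with ones on the subdiagonal, and let $x$ be the upper nilpotent Jordan block. The matrix $(\operatorname{tr}x^iu^j)_{0\le i,j<r}$ is triangular with diagonal entries $r-i$. It is therefore also invertible for some $x$ with distinct eigenvalues. Now conjugate this $x$ to diagonal form.

We next count solutions as in Friedland [Fr]. Consider the equations
$$\operatorname{tr}\Lambda^j(\delta u^{-1})=\operatorname{tr}\Lambda^j(C),\qquad j=1,\dots,r,$$
in the entries of a diagonal matrix $\delta$. The left sides are homogeneous of degrees $1,\dots,r$. Their only common zero is $0$: if $\delta$ has exactly $j\geq 1$ nonzero entries, the $j$-th left side is nonzero by (ii). So there are $r!$ solutions counted with multiplicity, all in $T$.

At most $r$ solutions are scalar. They are simple by (iii), as one sees by differentiating the power sums $\operatorname{tr}(\delta u^{-1})^j$. Since $r!>r$, there is a nonscalar solution.

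Stratify $T$ by the pattern of equal entries. We have shown that there are a nonscalar stratum $T_0$ and a class $C''\subset\overline C$ such that the irreducible pairs $(\delta,u)\in T_0\times C'$ with $\delta u^{-1}\in C''$ dominate $C'$. By submersivity these pairs form a variety of dimension
$$\dim C''+\dim C'-\dim G+\dim T_0.$$
Hence $\dim C''+\dim T_0\ge r^2-1$. This forces $C''=C$ and $T_0=T^{\rm reg}$, so $Y$ dominates $C'$.

Finally, $G\times^{N_G(T)}Y$ is an open subset of the irreducible variety $C\times C'$. So the Weyl group permutes the components of $Y$ transitively. ∎

**Lemma 3.3.** *Let $r\ge3$ and let $C$ be a regular class. Every rational function on $C$ invariant under conjugation by $T$ is algebraic over the field generated by the ratios $u_{ij}/(u^{-1})_{ij}$, $i\ne j$.*

*Proof.* Put $R(A)=(A_{ij}/\operatorname{adj}(A)_{ij})_{i\ne j}$, and regard it as a matrix with zero diagonal. The map $R$ is $T$-invariant. We must show that its generic rank on $C$ is $\dim C-\dim T=(r-1)^2$.

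Let $\lambda_i$ be the eigenvalues of $C$. The pairs $(\varepsilon,A)$, with $A$ a regular matrix of eigenvalues $\varepsilon\lambda_i$, form a smooth family over the $\varepsilon$-line. Its fibre at $\varepsilon\neq0$ is $\varepsilon C$, and $R(\varepsilon u)=\varepsilon^{2-r}R(u)$. By semicontinuity of rank it suffices to treat $\varepsilon=0$. For this it suffices to find one nonempty fibre of $R$ on the regular nilpotent class that is a finite union of $T$-orbits.

For regular nilpotent $A$ we have $\operatorname{adj}A=xy$, where $x$ is a column, $y$ is a row, and $Ax=0$, $yA=0$, $yx=0$. We work where no $x_i$ or $y_i$ vanishes. Using $T$ and a rescaling, normalize $x=(1,\dots,1)^t$. Then $A_{ij}=R_{ij}y_j$ for $i\ne j$, and $Ax=0$ determines the diagonal. Thus $A$ is linear in $y$ for fixed $R$. The other two equations become
$$(R-R^t)\,y^t=0,\qquad \sum_i y_i=0.\tag{3.1}$$
Suppose that (3.1) determines $y$ up to a scalar. Then the normalized matrices in the fibre are multiples $zA$, and $R(zA)=R(A)$ forces $z^{r-2}=1$. So it remains to find $A$ for which (3.1) has this property.

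Start with a regular nilpotent endomorphism $A$ and its $x,y$. To a symmetric bilinear form $\beta$ associate the alternating form
$$\sigma_\beta(v,w)=\beta(v,Aw)-\beta(Av,w).$$
A form with $\sigma_\beta=0$ is determined by $\beta(v,\cdot)$ for a cyclic vector $v$. So the kernel of $\beta\mapsto\sigma_\beta$ has dimension at most $r$, and the map is surjective. The kernel contains a nondegenerate form, the antidiagonal one in a Jordan basis. Hence every alternating form is $\sigma_\beta$ for some nondegenerate $\beta$.

Choose $\sigma_\beta$ pulled back from a general alternating form on $\mathbb C^r/\mathbb Cx$. Its radical meets $\ker y$ exactly in $\mathbb Cx$. Since $\beta(x,A\,\cdot)=0$, we may scale $\beta$ so that $\beta(x,\cdot)=y$.

Take a general $\beta$-orthogonal basis, scaled so that $x=(1,\dots,1)^t$. In this basis $\beta=\operatorname{diag}(y_i)$, all $y_i$ are nonzero, and
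$$(\sigma_\beta)_{ij}=y_iy_j(R_{ij}-R_{ji}).$$
Therefore $y'$ solves (3.1) exactly when the vector $(y'_i/y_i)$ lies in the radical and in $\ker y$. This means that $y'$ is proportional to $y$. ∎

## 4. Simple closed curves at a general representation

For $g\ge1$, let $\mathcal S$ be the set of nonseparating simple closed curves. For $g=0$, let it be the set of curves bounding a twice-punctured disc. Every curve of $\mathcal S$ is $a_1$, respectively $c_1c_2$, in some standard system.

**Proposition 4.1.** *The variety $X$ is irreducible, and $\chi_\delta$ is dominant for all $\delta\in\mathcal S$. For every standard system and general $\rho\in X$:*

(a) *If $g\ge1$, then $b_1$ has no zero entry in an eigenbasis of $a_1$.*

(b) *If $g=0$, then no $c_j$ has a zero off-diagonal entry in an eigenbasis of $c_1c_2$. Up to conjugacy, $(c_1,c_2)$ is general in $C_1\times C_2$. If $n\ge5$ and $j\ge3$, then $(c_1,c_2,c_j)$ is general in $C_1\times C_2\times C_j$.*

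*Proof.* (a) We first construct, for general $a_1\in T$, a representation in which $b_1$ has no zero entry. Such a representation is irreducible.

If $g\ge2$, any pair $(a_1,b_1)$ extends, because every element of $G$ is a commutator.

If $g=1$, we need $(c_1\cdots c_n)^{-1}$ to satisfy the hypothesis of Lemma 3.1. After a cyclic permutation, $C_1$ is regular. Take $c_1$ in companion form and the other $c_i$ upper triangular. Their product is Hessenberg with no zero on the subdiagonal, hence regular. For $r=2$ we also need trace different from $2$. If two classes are non-central, Lemma 3.2(a) provides this. If only one is, it follows from $X\ne\emptyset$, since $\operatorname{tr}[a_1,b_1]=2$ implies that the pair is reducible.

Now we prove connectedness. Let $\bar\Sigma$ be the closed surface and $H=\operatorname{Hom}(\pi_1\bar\Sigma,\mu_r)$. Tensoring gives a covering
$$X\times\operatorname{Hom}(\pi_1\bar\Sigma,\mathbb C^*)\to X_{\mathrm{GL}}$$
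with group $H$. By (F3), $H$ permutes the components of $X$ transitively.

The group $H$ is generated by characters dual to nonseparating curves. The character dual to $a_1$ acts as the twist along $a_1$ by a scalar. It fixes the component of the representation just constructed, because $T$ is connected and $b_1s$ never has a zero entry. Since $H$ is abelian and acts transitively, this character fixes every component. So $X$ is connected. The remaining claims follow from the construction.

(b) Here $X=X_{\mathrm{GL}}$ is irreducible. By Lemma 3.2(a), a product of two or more regular classes is dense in $G$. So a general pair $(c_1,c_2)$ extends to an irreducible representation. If $n\ge5$, so does a general triple $(c_1,c_2,c_j)$. In particular, $\chi_\delta$ is dominant for $\delta=c_1c_2$.

A general element of a non-central class has no zero off-diagonal entry. Thus the off-diagonal entries of $c_2$ and $c_1=\delta c_2^{-1}$ are nonzero, by Lemma 3.2(b) if $r\ge3$ and by irreducibility of the pair if $r=2$. For $n=4$ the same argument applies to $(c_3,c_4)$. For $n\ge5$ use the generality of the triple. ∎

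**Proposition 4.2.** *At a general $x\in X$, there are finitely many curves of $\mathcal S$ whose spaces $W_\gamma$ span $T_x^*X$ and whose interaction graph is connected. In this graph, $\gamma$ and $\gamma'$ are joined when $W_\gamma$ and $W_{\gamma'}$ are not Poisson orthogonal.*

*Proof.* Let $\Omega$ be an algebraic closure of $\mathbb C(X)$, and $\rho$ the generic representation over $\Omega$. We will define a subset $\mathcal S_0\subset\mathcal S$ with connected interaction graph. Let $\mathcal K\subset\Omega$ be the algebraic closure of the field generated by the $\chi_\gamma$ with $\gamma\in\mathcal S_0$.

It suffices to conjugate $\rho$ into $G(\mathcal K)$. Then all traces lie in $\mathcal K$, so $\mathcal K=\Omega$ and the $W_\gamma$ span at a general point. A finite connected subgraph will then do.

The set $\mathcal S_0$ will contain a curve $\delta$, which we diagonalize, so that $\delta\in T(\mathcal K)$. Since $\chi_\delta$ is dominant, distinct characters of $T$ take distinct values at $\delta$. By Vandermonde:

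$(*)$ If a Laurent polynomial on $T$ with coefficients in $\Omega$ takes values in $\mathcal K$ at all $\delta^m$, $m\in\mathbb Z$, then its coefficients lie in $\mathcal K$.

**Case $g\ge1$.** Put $\delta=a=a_1$ and $b=b_1$. Cutting $\Sigma$ along $a\cup b$ gives a surface whose boundary is a square. An embedded arc joining two opposite corners projects to a simple loop $e$. This loop crosses each of $a$ and $b$ exactly once, at the base point. Orient it to cross $a$ in the same direction as $b$.

These loops, together with $a$ and $b$, generate $\pi_1(\Sigma)$. Indeed, an arc parallel to two sides of the square can be given an embedded detour along any one standard generator of the cut surface. Also, $be$ is represented by a simple closed curve meeting $b$ once.

Let $\mathcal S_0$ consist of $a$ and the images of all the curves $b$, $e$, $be$ under powers of the Dehn twist along $a$. If $\gamma'$ meets $\gamma$ once, twisting along $\gamma$ changes $\operatorname{tr}\gamma'$ into $\sum_i\gamma'_{ii}s_i$. This is nonconstant in $s$ when $\operatorname{tr}\gamma'\ne0$. So such curves interact at a general point, and the graph is connected.

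Apply $(*)$ to $\operatorname{tr}\Lambda^j(bs)$ and $\operatorname{tr}\Lambda^j(es)$. All principal minors of $b$ and $e$ lie in $\mathcal K$. Hence $\mathcal K$ contains
$$b_{ii},\qquad b_{ij}b_{ji},\qquad b_{1i}b_{ij}b_{j1}+b_{1j}b_{ji}b_{i1}\quad(1,i,j\text{ distinct}).$$
It also contains the product of the last two summands, and therefore each of them. Conjugate by $T(\Omega)$ so that $b_{1j}=1$ for $j\ge2$. Since $b$ has no zero entry, we get $b\in G(\mathcal K)$.

Applying $(*)$ to $\operatorname{tr}(bses)$ gives $b_{ij}e_{ji}+b_{ji}e_{ij}\in\mathcal K$ for $i\ne j$. The product of these two summands is again in $\mathcal K$. Hence $e\in G(\mathcal K)$, as required.

**Case $g=0$.** Put $\delta=c_1c_2$ and $u=c_2$. Let $\mathcal S_0$ consist of $\delta$ and the images of the curves $c_1c_j$ and $c_2c_j$, $j\ge3$, under powers of the Dehn twist along $\delta$. For $v=c_j$ we have
$$\operatorname{tr}(usvs^{-1})=\sum_{i,l}u_{il}v_{li}\,s_l/s_i.\tag{4.1}$$
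The same formula holds with $c_1=\delta u^{-1}$ in place of $u$. By Proposition 4.1(b) these functions of $s$ are nonconstant. So every other curve of $\mathcal S_0$ interacts with $\delta$.

By $(*)$, both $u_{il}v_{li}$ and $(u^{-1})_{il}v_{li}$ lie in $\mathcal K$ for $i\ne l$. So do the ratios $u_{il}/(u^{-1})_{il}$. Conjugate by $T(\Omega)$ so that $u_{1l}=1$ for $l\ge2$.

For $r\ge3$, Lemmas 3.2(b) and 3.3 give $u\in G(\mathcal K)$. For $r=2$, the constants $\operatorname{tr}u$ and $\operatorname{tr}(\delta u^{-1})$ determine the diagonal of $u$ over $\mathcal K$, and $\det u=1$ determines $u_{21}$.

It follows that the off-diagonal entries of each $v=c_j$ lie in $\mathcal K$. Its fixed characteristic polynomial gives equations over $\mathcal K$ for its diagonal entries. The leading forms of these equations are the elementary symmetric functions, whose only common zero is $0$. So there are finitely many solutions, and $v\in G(\mathcal K)$. ∎

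## 5. The twist Hamiltonians generate all jets

For $\delta\in\mathcal S$, let $\mathcal L_\delta$ be the vector space spanned locally by
$$1,\qquad \text{the entries of } I_\delta,\qquad \tfrac12\operatorname{tr}I_\delta^2 .$$
It does not depend on the branch of $I_\delta$. So it defines a local system of functions on the connected open set where $\delta$ has distinct eigenvalues.

**Theorem 5.1.** *Exclude the Picard case, and let $x\in X$ be very general. The Lie algebra $\Lambda$ generated under the Poisson bracket by the germs at $x$ of the $\mathcal L_\delta$, $\delta\in\mathcal S$, surjects onto $\mathcal O_x/\mathfrak m_x^k$ for every $k$.*

*Proof.* Put $V=T_x^*X$. Let $\Lambda_m\subset S^mV$ be the image of $\Lambda\cap\mathfrak m_x^m$. We must prove $\Lambda_m=S^mV$ for all $m$. This is clear for $m=0$, and follows from Proposition 4.2 for $m=1$. Note that $\Lambda_2$ is a Lie subalgebra of $S^2V=\mathfrak{sp}(V)$ and that each $\Lambda_m$ is a $\Lambda_2$-module.

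**Step 1: derivatives along a twist orbit.** Fix $\delta\in\mathcal S$, and a standard system in which it is $a_1$ or $c_1c_2$. Let $\gamma$ be $b_1$ or $c_2c_3$ respectively.

Let $J_1,\dots,J_{r-1}$ be the coordinates of $I_\delta-I_\delta(x)$ in an orthonormal basis of $\mathfrak t$. Their differentials form a basis of $W_\delta$, which we thereby identify with $\mathfrak t^*$. The function $Q=\frac12\sum J_i^2$ lies in $\Lambda$. The operators $\partial_i=\{J_i,\cdot\}$ commute and kill all the $J_l$. Thus
$$(\operatorname{ad}Q)^m h=\sum J_{i_1}\cdots J_{i_m}\,\partial_{i_1}\cdots\partial_{i_m}h.\tag{5.1}$$

Let $h$ be a logarithm of an eigenvalue of $\gamma$. Let $\varphi(\theta)$ be its value at the twist of $x$ by $s=e^\theta$, for $\theta\in\mathfrak t$ near $0$. All derivatives $\partial^\nu h$ lie in $\Lambda$. Applying (5.1) to them gives:

$(**)$ The space $\Lambda_m\cap S^mW_\delta$ contains the degree $m$ Taylor term at $0$ of every derivative $\partial^\nu\varphi$.

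In particular, if some $\varphi$ is not a polynomial, then $\Lambda_m\neq0$ for every $m$.

Suppose now that $S^2W_\delta\not\subset\Lambda_2$. By $(**)$, there is a nonzero $q\in S^2\mathfrak t$ such that the second order operator $q(\partial)$ kills every $\varphi$. The set of $\theta$ where the twisted $\gamma$ has distinct eigenvalues is connected. So $q(\partial)$ kills every branch of the logarithm of every eigenvalue on this set.

**Step 2: expansions at infinity.** Assume $g\ge1$ or $r\ge3$. We claim that for each root $\alpha$ some branch has the form
$$\text{linear function of }\theta\ +\ \log\mu(z).\tag{5.2}$$
Here the $z_j$ are the exponentials of a basis of the root lattice, $\mu$ is holomorphic and nonzero at $z=0$, and the monomial $e^{\alpha(\theta)}$ has nonzero coefficient in $\log\mu$.

For $g\ge1$, fix $i$ and put $z_j=s_j/s_i$, so that $bs=s_i\,b\operatorname{diag}(z)$ with $z_i=1$. When the other $z_j$ vanish, $b\operatorname{diag}(z)$ has the simple eigenvalue $b_{ii}\ne0$. It continues as
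$$\mu(z)=b_{ii}+\sum_{j\ne i}\frac{b_{ij}b_{ji}}{b_{ii}}z_j+O(|z|^2).$$
Proposition 4.1(a) gives the claim.

For $g=0$ and $r\ge3$, put $u=c_2$, $v=c_3$ and $z_j=s_{j+1}/s_j$. Then
$$usvs^{-1}=\frac{s_1}{s_r}\;u\operatorname{diag}(1,z_1,z_1z_2,\dots)\;v\operatorname{diag}(\dots,z_{r-2}z_{r-1},z_{r-1},1).$$
Drop the scalar factor. On the $z_1$-axis the remaining matrix has rank one and trace
$$u_{r1}v_{1r}+z_1u_{r2}v_{2r}.$$
Both coefficients are nonzero by Proposition 4.1(b). This proves the claim for the root $s_2/s_1$. Reordering the basis gives the other roots.

The branch (5.2) is not a polynomial. Moreover, $q(\partial)$ kills linear functions and multiplies each exponential $e^{\lambda(\theta)}$ by $q(\lambda)$. So an operator as in Step 1 satisfies $q(\alpha)=0$ for every root $\alpha$. The squares of the roots span $S^2\mathfrak t^*$, so $q=0$. We have proved
$$S^2W_\delta\subset\Lambda_2\ \text{ for all }\delta\in\mathcal S,\qquad \Lambda_m\ne0\ \text{ for all }m.\tag{5.3}$$

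**Step 3: the case $g=0$, $r=2$.** Here $W_\delta$ is a line, and $Q$ itself gives $S^2W_\delta\subset\Lambda_2$. To obtain (5.3), we show that $\varphi$ is not a polynomial.

Use the coordinate $\theta$ with $e^\theta=s_2/s_1$. By (4.1),
$$e^\varphi+e^{-\varphi}=u_{12}v_{21}e^\theta+u_{21}v_{12}e^{-\theta}+\text{constant}.$$
If $\varphi$ is a polynomial, comparison of growth forces $\varphi=\pm\theta+\text{constant}$. Then
$$u_{12}u_{21}v_{12}v_{21}=1.\tag{5.4}$$
For $n\ge5$ this fails at a general point, because $v$ varies in $C_3$ independently of $(c_1,c_2)$.

For $n=4$, put $\tau_i=\operatorname{tr}c_i$, $w=\operatorname{tr}\delta$ and
$$F_{ij}(w)=w^2-\tau_i\tau_jw+\tau_i^2+\tau_j^2-4.$$
Fricke's formula for the trace of a commutator gives
$$u_{12}u_{21}=\frac{F_{12}(w)}{4-w^2},\qquad v_{12}v_{21}=\frac{F_{34}(w)}{4-w^2}.\tag{5.5}$$
So (5.4) at a general point means $F_{12}F_{34}=(w^2-4)^2$ as polynomials. If both factors equal $w^2-4$, then all $\tau_i$ vanish. Otherwise the factors are $(w-2)^2$ and $(w+2)^2$, and then all $\tau_i=\pm2$, with product $-16$. These are exactly the Picard parameters. So (5.3) holds in all the cases under consideration.

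**Step 4: conclusion.** Suppose that $S^2W$ and $S^2W'$ lie in $\Lambda_2$ and that $W,W'$ are not orthogonal. We have
$$\{v^2,v'^2\}=4\{v,v'\}\,vv',$$
and the pairs with $\{v,v'\}\ne0$ are dense in $W\times W'$. So $S^2(W+W')\subset\Lambda_2$.

Induction along the connected graph of Proposition 4.2 gives $\Lambda_2=\mathfrak{sp}(V)$. Each $S^mV$ is an irreducible $\mathfrak{sp}(V)$-module, and $\Lambda_m$ is a nonzero submodule. Hence $\Lambda_m=S^mV$. ∎

## 6. Proof of Theorem A

Let $P_k(X)$ be the bundle of $k$-jets of Darboux charts of $X$. Call a meromorphic function on it *fibrewise rational* if, locally over $X$, it is a quotient of polynomials in the jet coordinates with holomorphic coefficients. This notion depends only on the analytic structure of $X$.

**Theorem 6.1.** *Exclude the Picard case. A fibrewise rational meromorphic function $H$ on $P_k(X)$ that is invariant under a finite index subgroup $\Gamma'\subset\Gamma$ is constant.*

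*Proof.* Let $\mathcal A$ be the sheaf of holomorphic functions $h$ on $X$ such that the prolongation of $\xi_h$ to $P_k(X)$ kills $H$. It is a sheaf of Lie algebras, stable under analytic continuation. We show that $\mathcal L_\delta\subset\mathcal A$ for every $\delta\in\mathcal S$.

The compact torus is Zariski dense in $T$, and $\chi_\delta$ is dominant. So there is a point at which $\chi_\delta$ is a submersion and the eigenvalues of $\delta$ are distinct and of modulus one. Take a small connected neighbourhood $U$ of this point and a branch $I$ of $I_\delta$. Write $H=E/D$ over $U$, with $E,D$ polynomial in the jet coordinates.

Let $x\in U$ be a point where $I_0=I(x)$ has entries in $2\pi i\mathbb Q$. Put $Q_0=\frac12\operatorname{tr}(I-I_0)^2$. The flow $\Phi_z$ of $Q_0$ is the twist by $\exp z(I-I_0)$.

Choose $m\ge1$ such that $\exp(mI_0)=1$ and the $m$-th power of the Dehn twist lies in $\Gamma'$. For $z\in m\mathbb Z$, the germ of $\Phi_z$ at $x$ is then the germ of an element of $\Gamma'$.

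The field $\xi_{Q_0}$ vanishes at $x$. Its linear part has square zero, because the entries of $I$ Poisson commute. Therefore every Taylor coefficient of $\Phi_z$ at $x$ is a polynomial in $z$.

Fix $p\in P_k(X)$ over $x$, and write $\Phi_z$ also for the prolongation. Since $E$ and $D$ are polynomial along the fibres, every Taylor coefficient at $p$ of
$$(E\circ\Phi_z)\,D-(D\circ\Phi_z)\,E$$
is a polynomial in $z$. These polynomials vanish on $m\mathbb Z$, hence identically. Differentiating at $z=0$ gives $Q_0\in\mathcal A(U)$.

The admissible values $I_0$ affinely span $\mathfrak t$. So the functions $Q_0$ and the constants span $\mathcal L_\delta$ on $U$. By analytic continuation, $\mathcal L_\delta\subset\mathcal A$ wherever it is defined.

By Theorem 5.1, at a very general $x$ the stalk $\mathcal A_x$ contains functions with arbitrary $(k+1)$-jet. Their prolonged Hamiltonian fields span the tangent space of $P_k(X)$ at every point over $x$. So $dH$ vanishes on a dense set. Since $P_k(X)$ is connected, $H$ is constant. ∎

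*Proof of Theorem A.* By (F1), a rational first integral of $\mathcal F_k$ restricts, over a general $t\in B$, to a function as in Theorem 6.1. It is therefore constant on the general fibre of $P_k\to B$. Being a first integral, it is constant.

By (F4), a very general leaf $L$ of $\mathcal F_k$ is Zariski dense. The map $(p,p')\mapsto p'\circ p^{-1}$ sends $P_k\times P_k$ onto the variety of symplectic $k$-jets between fibres. It sends the dense subset $L\times L$ to jets of holonomy maps. ∎

The action of $G_k$ preserves $\mathcal F_k$. So the density of a leaf of $\mathcal F_k$ depends only on its projection to $M$. Call a leaf of $\mathcal F$ *good* if all its lifts to all the $P_k$ are Zariski dense. A very general point of $M$ lies on a good leaf. By Fubini's theorem, the leaf of almost every $\rho\in X$ is good.

## 7. Proofs of Theorem B and Corollary D

*Proof of Theorem B.* Suppose that $d=\operatorname{trdeg}_KK(y)$ satisfies $0<d<2N$.

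**Reduction to a finitely generated field.** In affine coordinates $Y$ on an open subset of $M$, the equations read $\partial_iY=f_i(Y)$, with $f_i$ polynomial over $K_0$. The ideal of $y$ in $K[Y]$ is stable under the derivations $D_i=\partial_i+f_i\cdot\partial_Y$.

Let $K_1$ be the field generated over $K_0$ by the coefficients of the reduced Gröbner basis of this ideal. For a basis element $F$, write $D_iF=F^{\partial_i}+F'$, where $F^{\partial_i}$ is obtained by differentiating the coefficients and $F'\in K_1[Y]$. Since $F$ is monic, $F^{\partial_i}$ is already in normal form. So it is the negative of the normal form of $F'$, and lies in $K_1[Y]$.

Thus $K_1$ is a differential field, finitely generated as a field over $\mathbb C$, and $\operatorname{trdeg}_{K_1}K_1(y)=d$.

**A bound on jets.** Choose a variety $S\to B$ with function field $K_1$. Let $\mathcal V\subset S\times_BM$ be the subvariety with generic point $y$. The derivations define a foliation on $S$, and $\mathcal V$ is invariant under the induced foliation on $S\times_BM$. Since $y$ is generic, $\mathcal V$ dominates $M$.

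Choose a very general $(s,x)\in\mathcal V$. Then $x$ lies on a good leaf, and $\mathcal V\to S$ is smooth of relative dimension $d$ at $(s,x)$. The local holonomy of $\mathcal F$ carries the germ $(\mathcal V_s,x)$ to germs of the form $(\mathcal V_{s'},x')$.

Let $\mathcal J_k$ be the variety of $k$-jets of $d$-dimensional submanifolds of the fibres of $M\to B$. The jets of the smooth germs $(\mathcal V_{s'},x')$ lie in a closed subvariety $Z_k\subset\mathcal J_k$ of dimension at most $\dim\mathcal V$.

Fix a Darboux chart $\psi$ at $x$ and put $V_0=\psi^{-1}(\mathcal V_s)$. The morphism
$$P_k\to\mathcal J_k,\qquad p\mapsto p(j^kV_0),$$
sends an open piece of a Zariski dense leaf into $Z_k$. So it sends all of $P_k$ into $Z_k$. In particular,
$$\dim\big(G_k\cdot j^kV_0\big)\le\dim\mathcal V\quad\text{for all }k.\tag{7.1}$$

**The contradiction.** Since $d<2N$, there is a function $f$ vanishing on $V_0$ with $df(0)\ne0$. Since $d>0$, there is a linear function $h$ that is nonzero on $T_0V_0$ and satisfies $\{h,f\}(0)\ne0$.

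The restriction of $\{h^j,f\}=jh^{j-1}\{h,f\}$ to $V_0$ vanishes to order exactly $j-1$. So the fields $\xi_{h^j}$, $2\le j\le k+1$, are linearly independent modulo the Lie algebra of the stabilizer of $j^kV_0$. The orbit in (7.1) therefore has dimension at least $k$, a contradiction. This proves the first assertion.

**Towers.** Suppose that $y$ has transcendence degree $2N$ over $K$, and let $L/K$ be one step of the tower. By the first assertion, it suffices to show that $y$ is not algebraic over $L$. This is clear if $\operatorname{trdeg}_KL<2N$.

Suppose that $L/K$ is strongly normal and that $y$ is algebraic over $L$. In a universal differential field, take a $K$-isomorphic copy $L'$ of $L$ that is algebraically independent from $L$ over $K$. Then $y$ has transcendence degree $2N$ over $L'$.

By the definition of strong normality [Ko, Ch. VI], $LL'$ is generated over $L'$ by finitely many constants. Adjoin them one at a time. Each step has transcendence degree at most $1<2N$, so $y$ still has transcendence degree $2N$ over $LL'$. This is absurd. ∎

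*Proof of Corollary D.* Choose a Darboux chart $\psi:U\to X$, with $U\subset\mathbb C^{2N}$ open, such that $f\circ\psi=z_1$. Let $\mathrm{RH}_t:M_t\to X$ be the monodromy map, for $t\in\tilde B$. For $k\ge1$ consider
$$\Psi:\tilde B\times U\to P_k\times\mathbb C^{2N},\qquad (t,z)\mapsto\big(j_0^k(\mathrm{RH}_t^{-1}\circ\psi(z+\cdot)),\,z\big).$$
For almost every $z$, the image of $\tilde B\times\{z\}$ is Zariski dense in $P_k\times\{z\}$. So $\Psi$ has Zariski dense image.

The morphism $(p,z)\mapsto z_1+(p^{-1})_1$ maps $P_k\times\mathbb C^{2N}$ to the bundle of fibrewise $k$-jets of functions on $M$. It is dominant by Darboux's theorem. Its composite with $\Psi$ is the fibrewise $k$-jet of $f\circ\mathrm{RH}$. These jets are therefore Zariski dense, which is the assertion. ∎

## 8. Proof of Theorem C

Let $r=2$. Consider a closed algebraic subvariety of $M$ that is a union of leaves. Identify its fibre over a point $t$ with an analytic subset of $X$. Call an irreducible component $Z$ of such a fibre an *invariant component*. It is preserved by a finite index subgroup of $\Gamma$.

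The next lemma is where we use that $Z$ is algebraic in $M_t$.

**Lemma 8.1.** *If $\delta\in\mathcal S$ and $\operatorname{tr}\delta$ is nonconstant on $Z$, then the Hamiltonian field of $\operatorname{tr}\delta$ is tangent to $Z$.*

*Proof.* Suppose that $\operatorname{tr}\delta$ omitted $[-2,2]$ on the smooth locus $Z_{\rm reg}$. The eigenvalue of $\delta$ of modulus less than one would be a bounded holomorphic function on a connected smooth algebraic variety. It would be constant, a contradiction. By the open mapping theorem, $\operatorname{tr}\delta$ therefore takes on $Z_{\rm reg}$ all values in some subinterval of $(-2,2)$.

Consider a point where $\operatorname{tr}\delta=2\cos\pi\theta$ with $\theta$ irrational. The orbit of any nontrivial power of the Dehn twist is dense in the circle of unitary twists of this point. Since $Z$ is closed, the field is tangent to $Z$ there.

The locus of tangency is an analytic subset of $Z_{\rm reg}$. It contains uncountably many level hypersurfaces, so it is all of $Z_{\rm reg}$. ∎

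*Proof of (1).* The Zariski closure of the leaf of $\rho$ is a union of leaves. Its fibre contains the orbit of $\rho$ under a finite index subgroup of $\Gamma$. So one of its components $Z$ is Zariski dense in $X$.

All traces of curves of $\mathcal S$ are then nonconstant on $Z$. By Proposition 4.2, $Z$ contains a point where their Hamiltonian fields span the tangent space of $X$. Lemma 8.1 gives $Z=X$. Hence the leaf is Zariski dense in $M$. ∎

**Proposition 8.2.** *Let $g=0$. If an invariant component $Z$ has positive dimension and contains a representation $\rho$ with Zariski dense image, then $Z=X$.*

*Proof.* **Choice of generators.** There is a standard system in which the traceless parts of the $\rho(c_i)$ span $\mathfrak{sl}_2$. Suppose otherwise. Any $n-1$ of the $c_i$ generate the nonabelian image. So in every standard system the traceless parts span a plane $\Pi$, and any $n-1$ of them already span it.

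A Hurwitz move $(c_i,c_{i+1})\mapsto(c_ic_{i+1}c_i^{-1},c_i)$ keeps $n-1$ generators, so it keeps $\Pi$. Put $c_i$ first by a cyclic permutation, and then move it to the last place. This conjugates all the other generators by $c_i$. Hence $\operatorname{Ad}(c_i)\Pi=\Pi$ for every $i$, contradicting Zariski density.

Fix such a system. The functions $\operatorname{tr}c_ic_j$, $i\ne j$, give the Gram matrix of the traceless parts. A first order deformation of a spanning family that preserves its Gram matrix is an infinitesimal rotation, that is, an infinitesimal conjugation. So the differentials $d\operatorname{tr}c_ic_j$ span $T_\rho^*X$.

Call a pair $\{i,j\}$ *moving* if $\operatorname{tr}c_ic_j$ is nonconstant on $Z$. Some pair is moving, since $\dim Z>0$. By Lemma 8.1, it suffices to prove that all pairs are moving.

**A moving pair next to a non-moving pair.** Suppose that $\{i,j\}$ is moving and $\{i,l\}$ is not. Let $\delta$ be $c_ic_j$ or $c_jc_i$, according to the cyclic order of $i,j,l$. Then $\delta$ is the product of the first two generators of a standard system whose third generator is $c_l$.

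Put $u=c_i$ and $v=c_l$. Near a general point of $Z$, write $\delta=\operatorname{diag}(\mu,\mu^{-1})$, with $\mu$ nonconstant. By (5.5), $u_{12}u_{21}\ne0$ there. By Lemma 8.1, the function (4.1) is constant in $s$. So $v$ is diagonal, and its two entries are distinct constants.

Since $\operatorname{tr}u$ and $\operatorname{tr}uv$ are constant, so are $u_{11}$ and $u_{22}$. Finally,
$$\operatorname{tr}c_j=\mu u_{22}+\mu^{-1}u_{11}$$
is constant while $\mu$ is not. Hence $u_{11}=u_{22}=0$. We have shown that $c_i$ and $c_j$ are antidiagonal and $c_l$ is diagonal.

**Conclusion.** Keep these $i,j,l$, and apply the same result to the other indices. If $\{i,j'\}$ is moving, then $c_{j'}$ normalizes the maximal torus containing $c_l$. If $\{i,l'\}$ is not moving, then $c_{l'}$ commutes with $c_ic_j$ or $c_jc_i$, so it lies in that torus.

Thus a general representation in $Z$ preserves a line in $\mathfrak{sl}_2$. This is a closed condition, so it holds for $\rho$, a contradiction.

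Therefore, if one pair containing $i$ is moving, all pairs containing $i$ are moving. It follows that all pairs are moving. ∎

*Proof of (2).* If the solution is not algebraic, the Zariski closure of its leaf has dimension greater than $\dim B$. A component of its fibre through $\rho$ then has positive dimension. Apply Proposition 8.2. ∎

*Proof of (3).* An irreducible subgroup of $\mathrm{SL}_2$ that is not Zariski dense either normalizes a maximal torus or is binary tetrahedral, octahedral or icosahedral. Only finitely many points of $X$ have image of the last three types.

In the first case, a positive even number of the $c_i$ are antidiagonal, and these have trace zero. By hypothesis there are exactly two. There are finitely many choices for the diagonal generators. One antidiagonal generator can be normalized by conjugation, and the relation determines the other. So all but finitely many points of $X$ have Zariski dense image.

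Let $y$ be a solution that is not algebraic over $K_0$. Its Zariski closure in $M$ is a union of leaves, with fibres of positive dimension. By Proposition 8.2 it equals $M$. So $y$ is generic, and Theorem B applies. ∎
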